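\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Nonlinear H\"older-Brascamp-Lieb inequalities]
{Finite bounds for nonlinear H\"older-Brascamp-Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exponents for which a local Brascamp-Lieb inequality holds are
characterized, up to endpoints, for arbitrary smooth submersions.
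For analytic maps the criterion compares orders of vanishing of Jacobians,
and extends the codimension condition of Bennett, Carbery, Christ, and Tao.
A discrete analogue for algebraic varieties is proved with endpoints included.
\end{abstract}
\maketitle

\section{Formulation}

Let $\Omega\subset\R^n$ be open, and let $\pi_j:\Omega\to\R^{n_j}$,
$1\le j\le m$, be $C^\infty$ submersions. Call
$(p_1,\dots,p_m)\in[1,\infty]^m$ \emph{admissible} if for each compact
$K\subset\Omega$ there is $C<\infty$ such that
\begin{equation}\label{main}
\int_K\prod_{j=1}^m f_j(\pi_j(x))\,dx\le C\prod_{j=1}^m\|f_j\|_{L^{p_j}}
\end{equation}
for all nonnegative measurable $f_j$. Which exponents are admissible?

For linear maps, Bennett, Carbery, Christ, and Tao \cite[Theorem 2.2]{BCCT}
showed that the answer is
\begin{equation}\label{linear}
\codim V\ge\sum_j p_j^{-1}\codim\pi_j(V)\quad\text{for every subspace }V\subset\R^n.
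\end{equation}
When $n=\sum_j n_j/p_j$, a dilation turns this into their criterion for the
inequality on all of $\R^n$ \cite[Theorem 2.1]{BCCT}.

The nonlinear problem has been solved in several regimes.
Bennett, Bez, Buschenhenke, Cowling, and Flock \cite{BBBCF} proved
\eqref{main} near any point at which the linearized inequality holds on $\R^n$.
Curvature can produce many further inequalities, however, and \eqref{main}
includes the $L^p$ improving problem for Radon-like transforms.
When all fibers are curves, the admissible exponents were found up to endpoints by
Tao and Wright \cite{TW} for $m=2$, and by Stovall \cite{Stovall} for all $m$.
For fibers of higher dimension, Gressman \cite{G1} gave a necessary and
sufficient testing condition for algebraic incidence relations and for exponents
obeying a scaling identity. See \cite{Duncan,G2,Rose} for related results.

Here we determine the admissible exponents up to endpoints, with no hypothesis on
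the number of maps, the dimensions of their fibers, their curvature, or scaling.

The induction of \cite{BCCT} passes to the quotient by a critical subspace,
which has no nonlinear counterpart. Instead we localize a set $E$ to a
succession of semialgebraic boxes $B_\lambda$, $0<\lambda<1$. Each nearly
maximizes $|B|^{-\lambda}$ times the mass that $B$ receives from the preceding
stage. Roughly speaking, $\log|E|$ is then at most the average of
$\log|B_\lambda|$, while $\log|\pi_j(E)|$ is at least the average of
$\log|\pi_j(B_\lambda)|$. Thus an inequality for boxes passes to $E$.
Sets of maximal weighted density are familiar from two-ends arguments, as in
\cite{TW}, and from the work of Wang and Zahl \cite{WZ}. The use of entropy for
Brascamp-Lieb inequalities follows \cite{CC}.

\section{Results}

\begin{definition}
A \emph{box of degree $r$} in $\R^n$ is a set
\[
B=\{x:\ 0\le x_i-P_i(x_1,\dots,x_{i-1})\le w_i\ \text{ for }1\le i\le n\},
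\]
where $0<w_i\le1$ and the $P_i$ are polynomials of degree at most $r$.
Its measure is $|B|=\prod_iw_i$. Its \emph{normalized coordinates} are
$u_i=(x_i-P_i)/w_i\in[0,1]$.
\end{definition}

\begin{theorem}\label{thm:smooth}
Let the $\pi_j$ be smooth submersions and let $p_j\in[1,\infty]$.
The following are equivalent.
\begin{enumerate}
\item[(a)] $(sp_1,\dots,sp_m)$ is admissible for every $s>1$.
\item[(b)] For every $r$, every $\eps>0$, and every compact $K\subset\Omega$,
there is $C<\infty$ such that
\[
|B|^{1+\eps}\le C\prod_j|\pi_j(B)|^{1/p_j}
\quad\text{for all boxes $B\subset K$ of degree $r$.}
\]
\end{enumerate}
\end{theorem}

By H\"older's inequality, (a) says exactly that $(p_j^{-1})$ lies in the closure
of the set of reciprocals of admissible exponents.

For analytic maps the criterion becomes algebraic.
Let $F(t,u)$ be a real analytic germ at the origin of $\R\times\R^n$, with values
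in $\R^d$. Write $\nu(F)$ for the largest $\nu$ such that $t^\nu$ divides every
$d\times d$ minor of $\partial_uF$. A \emph{degeneration} is such a germ $\Phi$,
with values in $\Omega$, for which $\det\partial_u\Phi\not\equiv0$.

\begin{theorem}\label{thm:analytic}
If the $\pi_j$ are real analytic submersions, then {\rm(a)} holds if and only if
\begin{equation}\label{orders}
\nu(\Phi)\ge\sum_jp_j^{-1}\,\nu(\pi_j\circ\Phi)
\quad\text{for every degeneration }\Phi.
\end{equation}
\end{theorem}

If the $\pi_j$ are linear and $\Phi(t,u)=u'+tu''$, where $u'\in V$ and
$u''\in V^\perp$ are the components of $u$, then \eqref{orders} is
\eqref{linear}. The integer $\nu(\Phi)$ plays the part of the log discrepancy of
a valuation in birational geometry.

\begin{remark}
Theorem~\ref{thm:analytic} is false with admissibility of $(p_j)$ in place of (a).
On $\R^3$ take $\pi_1=x_1$ and $\pi_2=x_1+x_2^2x_3^2$. The form \eqref{main} is
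then controlled by convolution with a kernel of size $y^{-1/2}\log(1/y)$.
By Young's inequality, $p_1=p_2=4/3$ satisfies (a), hence \eqref{orders}.
Yet for $f_1=f_2=1_{[0,\delta]}$ and $K=[0,1]^3$ the left side of \eqref{main} is
at least $c\delta^{3/2}\log(1/\delta)$, while the right side is $C\delta^{3/2}$.
For $\pi_2=x_1+x_2^2$ the closure of the admissible set is the same, and this
endpoint is admissible by the Hardy-Littlewood-Sobolev inequality.
We do not decide which boundary points are admissible. In particular, the endpoint
assertions of \cite{BCCT,BBBCF,G1} are not reproved here.
\end{remark}

In the discrete setting no endpoint is lost. Let $\K$ be an algebraically closed
field and $X\subset\K^N$ an irreducible affine variety of dimension $n$.
Let $\pi_j:X\to\K^{n_j}$ be given by polynomials of degree at most $d$, where
$d\ge1$. Put
\[
\kappa=\max_V\Big(\dim V-\sum_jp_j^{-1}\dim\pi_j(V)\Big)\ge0,
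\qquad
C_0=((m+1)d)^n\deg X\prod_j(n_j!)^{1/p_j},
\]
where $V$ ranges over the irreducible closed subvarieties of $X$.

\begin{theorem}\label{thm:discrete}
Let $f_j:\K^{n_j}\to[0,\infty)$. If $\kappa=0$, then
\begin{equation}\label{disc}
\sum_{x\in X}\prod_jf_j(\pi_j(x))\le C_0\prod_j\|f_j\|_{\ell^{p_j}}.
\end{equation}
For any value of $\kappa$, and any finite subfield $\F_q\subset\K$,
\begin{equation}\label{finite}
\sum_{x\in X\cap\F_q^N}\prod_jf_j(\pi_j(x))\le C_0\,q^{\kappa}\prod_j\|f_j\|_{\ell^{p_j}}.
\end{equation}
If $\K=\overline\F_p$, the exponent $\kappa$ cannot be lowered, and $\kappa=0$ is
necessary for \eqref{disc} to hold with any constant.
\end{theorem}

Inequality \eqref{disc}, applied to each irreducible component, proves a
conjecture of Slavov \cite[\S1.3]{Slavov}. Homomorphisms were treated in
\cite[Theorem 2.4]{BCCT} and \cite{CDKSY}. Polynomial maps on $\mathbb Z^n$ were
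treated by Johnsrude \cite{Johnsrude}, under a scaling condition and a condition
on their differentials. Inequality \eqref{finite} gives the sharp power of $q$ for
averages over arbitrary varieties, a problem studied in \cite{CSW}.

\section{An application to Radon-like transforms}

Let $\gamma(s)=(s^\alpha)_{1\le|\alpha|\le d}$ for $s\in\R^k$.
Let $N_l$ be the number of monomials of degree $l$ in $k$ variables, and put
$N=\sum_{l=1}^dN_l$ and $D=\sum_{l=1}^dlN_l$.

\begin{corollary}
Let $\pi_1(x,s)=x$ and $\pi_2(x,s)=x+\gamma(s)$ on $\R^N\times\R^k$.
Then $(p_1,p_2)$ is admissible if $(p_1^{-1},p_2^{-1})$ is interior to the convex
hull of
\[
(0,0),\quad(1,0),\quad(0,1),\quad
\Big(\frac{D-N+k}{D},\frac ND\Big),\quad\Big(\frac ND,\frac{D-N+k}{D}\Big).
\]
It is not admissible if that point lies outside the hull.
\end{corollary}

For $k=1$ this is due to Christ \cite{Christ}, and for $d=2$ to Ricci \cite{Ricci}.

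\begin{proof}
Write $\nu=\nu(\Phi)$ and $\nu_j=\nu(\pi_j\circ\Phi)$. Interchanging the two maps
amounts to replacing $\gamma$ by $-\gamma$, which affects nothing below.
The degenerations $(x_\alpha,s)=(t^{|\alpha|}u_\alpha,tu')$ and $(x,s)=(tu,u')$
have $(\nu,\nu_1,\nu_2)=(D+k,D,D)$ and $(N,N,N-k)$ respectively.
With the symmetry, this proves necessity. Since $\nu\ge\nu_j$, it remains to show
that every degeneration $\Phi=(x,s)$ satisfies
\begin{equation}\label{veronese}
(D-N+k)\nu_1+N\nu_2\le D\nu .
\end{equation}

Let $\OO$ be the ring of convergent power series in $(t,u)$, localized at the prime
ideal $(t)$. It is a discrete valuation ring. Let
$M=\bigoplus_i\OO\,\partial_{u_i}$, let $M_j\subset M$ be the annihilator of
$\pi_j\circ\Phi$, and put
\[
L=\{\xi x:\xi\in M\}\subset\OO^N,\qquad L_j=\{\xi s:\xi\in M_j\}\subset\OO^k.
\]
The image of $M$ under $\xi\mapsto(\xi(\pi_j\circ\Phi),\xi s)$ has colength $\nu$,
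and its projection to $\OO^N$ has colength $\nu_j$. Hence $L$ has colength
$\nu_1$, and $L_j$ has colength $\alpha_j=\nu-\nu_j$.

If $\xi\in M_1$ and $\zeta\in M$, then $\xi(\zeta x)=[\xi,\zeta]x\in L$.
So for $\zeta\in M_2$ and $\xi_i\in M_1$, the module $L$ contains
\[
\xi_{l-1}\cdots\xi_1\zeta\,\gamma(s)=\gamma^{(l)}(s)[\zeta s,\xi_1s,\dots,\xi_{l-1}s]
+\text{terms involving }\gamma^{(i)}(s),\ i<l.
\]
The derivatives $\gamma^{(l)}(s)$ together give an isomorphism
$\bigoplus_{l=1}^d\Sym^l\OO^k\to\OO^N$. Therefore $\nu_1$ is at most the sum over
$l$ of the colengths of $L_2L_1^{l-1}$ in $\Sym^l\OO^k$.

By the theory of elementary divisors there is a basis $(e_i)$ over the fraction
field, with unit determinant, such that $L_1=\bigoplus t^{a_i}\OO e_i$ and
$L_2=\bigoplus t^{b_i}\OO e_i$. Here $\sum a_i=\alpha_1$ and $\sum b_i=\alpha_2$.
For $|\beta|=l$, the module $L_2L_1^{l-1}$ contains $t^he^\beta$, where
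\[
h=\min_{i:\beta_i>0}(\beta\cdot a-a_i+b_i)\le l^{-1}\big((l-1)\beta\cdot a+\beta\cdot b\big).
\]
Summing over $\beta$ bounds its colength by $k^{-1}N_l((l-1)\alpha_1+\alpha_2)$.
Thus $k\nu_1\le(D-N)\alpha_1+N\alpha_2$, which is \eqref{veronese}.
\end{proof}

\section{Covering by boxes}

\emph{Definable} will mean definable in the o-minimal structure
$\R_{\rm an,exp}$, which contains all semialgebraic and all bounded subanalytic
sets. We use cell decomposition, piecewise smoothness and monotonicity, uniform
finiteness, and definable choice \cite{DM}. We also use the theorem of Comte, Lion,
and Rolin \cite{CLR}: the Lebesgue measure of the members of a semialgebraic family
of bounded sets is a definable function of the parameters.

Let $T$ range over a definable family of subsets of $\R^n$. Consider the closed
cubes of a grid of side $s\le1$ that lie in a fixed bounded region. Then
\begin{equation}\label{grid}
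\text{at most $Cs^{1-n}$ of these cubes meet both $T$ and its complement.}
\end{equation}
This is clear for $n=1$. It follows in general by induction, since such a cube
either has a face with the same property or contains a connected component of $T$
or of its complement. Consequently the points of the region lying within distance
$s$ of both $T$ and its complement form a set of measure at most $Cs$.

The next lemma is a relative of the Yomdin-Gromov lemma \cite{BN,YC}. Two features
are essential: the degree $r$ does not depend on the family, and the factor
multiplying $|T|$ is close to $1$.

\begin{lemma}\label{cover}
For every $n$ and $\eps>0$ there is $r$ with the following property.
For each definable family of sets $T\subset[0,1]^n$ there is $C$ such that, for all
$\eta,\rho\in(0,\frac12]$, each $T$ can be covered by at most
$C\eta^{-C}\rho^{-\eps}$ boxes of degree $r$, of total measure at most
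$(1+\eta)|T|+\rho$.
\end{lemma}

\begin{proof}
Call this assertion $(A_n)$. Let $(B_n)$ be the following stronger one.
Given also a definable family of functions $\phi:\R^n\to[0,1]$, the cover can be
chosen so that on each box $\phi$ is within $\rho$ of a polynomial of degree at most
$r$, except for some boxes of total measure at most $\rho$. In proving either
assertion we may lose constant factors in $\eta$ and $\rho$. Assertion $(A_1)$ is
clear.

\emph{$(B_{n-1})$ implies $(A_n)$.} By cell decomposition, and after closing up the
vertical fibers, we may assume that
\[
T=\{(x',x_n):x'\in T',\ \phi(x')\le x_n\le\phi(x')+w(x')\},
\]
with $\phi$ extended by zero outside $T'$. Put $s_i=\rho(1+\eta)^i$. Split $T'$ into
$T_0'=\{w\le s_0\}$ and the sets $T_i'=\{s_{i-1}<w\le s_i\}$. There are
$i_0\le C\eta^{-1}\log(1/\rho)$ pieces. Apply $(B_{n-1})$ to each pair
$(T_i',\phi)$, with a smaller $\eps$ and with $\rho'=\eta\rho/i_0$ in place of $\rho$.
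Over a box on which $\phi$ is approximated by $P$, use the box
\[
P(x')-\rho'\le x_n\le P(x')+s_i+\rho'.
\]
If its height exceeds $1$, or if the box below is exceptional, use $0\le x_n\le1$
instead. These boxes cover $T$, their number is as required, and their total
measure is at most $(1+C\eta)|T|+C\rho$.

\emph{$(A_n)$ implies $(B_n)$.} Fix an integer $k\ge4n/\eps$. Replacing $\rho$ by
$\rho\eta^k$, we may assume that $\sigma=\rho^{1/k}\le\eta$. We shall use $(A_n)$
with a small exponent $\eps'$, depending only on $k$ and $\eps$. Let $r'$ be the
corresponding degree.

Consider any box $B$ of degree $r'$, and regard $\phi$ as a function of its
normalized coordinates $u\in[0,1]^n$. Let $Z$ be the set of $u$ near which $\phi$ is
not $C^k$, or at which $|\partial^\alpha\phi|>\sigma^{-|\alpha|}$ for some
$|\alpha|\le k$. We claim that $|Z|\le C\sigma$.
The points of the first kind form a null set. For the others, fix $|\beta|<k$ and
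a line parallel to the $i$-th axis. The part of this line where $\phi$ is locally
$C^k$ and $|\partial^\beta\phi|\le\sigma^{-|\beta|}$ consists of boundedly many
intervals on which $\partial^\beta\phi$ is monotone. The integral of
$|\partial_i\partial^\beta\phi|$ over it is therefore at most $C\sigma^{-|\beta|}$.
Hence $|\partial_i\partial^\beta\phi|>\sigma^{-|\beta|-1}$ only on a subset of length
at most $C\sigma$. Considering an offending $\alpha$ of least order proves the claim.

Divide $[0,1]^n$ into cubes of side $1/\lceil\sigma^{-2}\rceil$. Each corresponds to
a box of degree $r'$. Call this box \emph{good} if the cube misses $Z$. On a good
box, $\phi$ is within $C\sigma^{-k}\sigma^{2k}=C\rho$ of its Taylor polynomial,
which has degree at most $k\max(r',1)$ in $x$. The other cubes lie in the
$\sqrt n\sigma^2$-neighborhood of $Z$, which has measure at most $C\sigma$ by
\eqref{grid}. So $B\cap[0,1]^n$ is covered by good boxes together with a definable
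\emph{remainder} of measure at most $C\sigma|B|$.

Now proceed in rounds $i=0,\dots,k$, starting with the single set $T$. In round $i$
we are given $M_i$ sets. Cover each of them by $(A_n)$, with additive error
$\rho/M_i$. If $i<k$, retain the good sub-boxes of the resulting boxes and pass
their remainders to the next round. If $i=k$, declare the resulting boxes
exceptional. Each round involves a fixed definable family, and the same degree $r'$
serves in all of them.

We have $M_{i+1}\le C\eta^{-C}M_i(M_i/\rho)^{\eps'}$. For small $\eps'$ this gives
$M_i\le C\eta^{-C}\rho^{-\eps/2}$ for all $i\le k+1$. Subdivision multiplies the
count by at most $C\sigma^{-2n}\le C\rho^{-\eps/2}$. If $V_i$ is the total measure of
the boxes produced by $(A_n)$ in round $i$, then
\[
V_0\le(1+\eta)|T|+\rho,\qquad V_{i+1}\le C\sigma V_i+\rho.
\]
Hence $\sum_iV_i\le(1+C\eta)|T|+C\rho$ and $V_k\le C\rho$.
\end{proof}

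\begin{lemma}\label{smoothcover}
Let $I\subset\R^n$ be a cube of side at most $1$, let $F_1,\dots,F_s$ be smooth
submersions defined near $I$, and fix $r'$. Consider the sets
$T=I\cap\bigcap_iF_i^{-1}(W_i)$, where the $W_i$ are boxes of degree $r'$.
The conclusion of Lemma~\ref{cover} holds for these sets, with $r$ depending only on
$n$ and $\eps$. Moreover, each such $T$ of positive measure contains a box of degree
$r$ and of measure at least $C^{-1}|T|^{1+\eps}$.
\end{lemma}

\begin{proof}
Let $\eps'$ be small in terms of $\eps$. Divide $I$ into $R\le C\rho^{-\eps'}$ cubes
$I'$, on each of which every $F_i$ is within $\rho$ of a Taylor polynomial $F_i'$ of
fixed degree. Let $W_i^+$ be the closed $\rho$-neighborhood of $W_i$, and let $W_i^-$
consist of the points at distance more than $\rho$ from the complement of $W_i$.
The sets $T_{I'}^\pm=I'\cap\bigcap_i(F_i')^{-1}(W_i^\pm)$ belong to a fixed
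semialgebraic family, and $T^-_{I'}\subset T\cap I'\subset T^+_{I'}$.
At a point of $T^+_{I'}\setminus T^-_{I'}$, some $F_i$ takes a value within $2\rho$ of
$\partial W_i$. Since the $F_i$ are submersions, \eqref{grid} gives
\[
\sum_{I'}|T^+_{I'}\setminus T^-_{I'}|\le C\rho.
\]
The first assertion follows by covering each $T^+_{I'}$ with additive error $\rho/R$.

For the second, let $\rho$ be a small multiple of $|T|$. Then one of the sets
$S=T^-_{I'}$ has $|S|\ge C^{-1}|T|^{1+\eps'}$. Cover $S$ by $M\le C|S|^{-\eps'}$ boxes
of total measure at most $2|S|$. Those with $|B\cap S|<|B|/4$, together with those
with $|B|<|S|/(4M)$, cover at most three quarters of $S$. Choose a box $B$ of neither
kind. In its normalized coordinates, $B\cap S$ belongs to a fixed semialgebraic
family and has measure at least $1/4$. By \eqref{grid} it contains a cube of side
$C^{-1}$. This cube corresponds to the required box.
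\end{proof}

\section{Proof of Theorem~\ref{thm:smooth}}

That (a) implies (b) is seen by taking $f_j=1_{\pi_j(B)}$. Assume (b). Discard the
indices with $p_j=\infty$, and put $c_j=1/p_j$. We shall show that each point of
$\Omega$ is the center of a cube $K$ such that, for all small $\theta>0$,
\begin{equation}\label{sets}
|E|^{1+O(\theta)}\le C\prod_j|\pi_j(E)|^{c_j}\quad\text{for all compact }E\subset K.
\end{equation}
Constants implicit in $O(\cdot)$ depend only on $m$. Constants $C$ may depend on
$\theta$ and on the data, but not on $E$ or on the parameters $k,\delta,\lambda$ below.

This suffices. Suppose that $\|f_j\|_{sp_j}=1$, and let $1<s'<s$. For integers
$i_j\ge0$, consider the subset of $K$ on which $2^{i_j-1}<f_j\circ\pi_j\le2^{i_j}$ for
every $j$, the lower bound being omitted when $i_j=0$. By \eqref{sets}, inner
regularity, and Chebyshev's inequality, it has measure at most
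$C\prod_j2^{-i_js/s'}$. Summing over $(i_j)$ gives (a).

\subsection*{Coordinates}
We may assume that $\pi_j$ consists of the first $n_j$ components of a
measure-preserving local diffeomorphism $\Pi_j$. Indeed, if $n_j=n$, replace $\pi_j$
by the identity, which changes (b) and \eqref{sets} only by constants. Otherwise
complete $\pi_j$ to a coordinate system, and replace the last coordinate by a
primitive, in that variable, of the density of Lebesgue measure.

After translating, choose $K$ so small that each $\Pi_j(K)$ lies in a cube
$I_j\subset[0,1]^n$ near which $\Pi_j^{-1}$ and all $\Pi_i\circ\Pi_j^{-1}$ are defined.
If $T$ is the intersection of $K$ with some sets $\Pi_j^{-1}(B_j)$, where the $B_j$
are boxes, then Lemma~\ref{smoothcover} applies to $T$ and to each $\Pi_i(T)$.

Put $\eps=\theta^2$. Fix a degree $r$ that serves in Lemmas~\ref{cover}
and~\ref{smoothcover} for this $\eps$, in all dimensions up to $n$. For the rest of
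this section all boxes have degree $r$.

\subsection*{Two lemmas}
Let $0<\lambda<1$, and put
\[
\tau=1-\lambda,\qquad\eta=\tau/2,\qquad\zeta=\eta\log(1/\eta).
\]
Call a probability measure $\mu$ on $B\cap[0,1]^d$, where $B$ is a box,
\emph{$\lambda$-regular in $B$} if
\[
\mu(T)\le e^\eta(|T|/|B|)^\lambda\quad\text{for every box }T.
\]
In that case H\"older's inequality gives, for boxes $T_i$ and weights $s_i\ge0$,
\begin{equation}\label{holder}
\sum_{i=1}^Ms_i^\lambda\mu(T_i)\le e^\eta M^\tau\Big(|B|^{-1}\sum_{i=1}^Ms_i|T_i|\Big)^\lambda.
\end{equation}
For a bounded probability density $g$ vanishing outside $B$, Jensen's inequality gives
\begin{equation}\label{J}
J_\lambda(g,B):=\int g\log g+\lambda\log|B|\ \ge\ \tau\log(1/|B|)\ \ge\ 0.
\end{equation}

\begin{lemma}\label{decomp}
Let $g$ be a bounded probability density on $[0,1]^n$ that vanishes outside finitely
many boxes $T_i$. Put $H=\sum_i|T_i|^\lambda$. Then $g$ is a countable convex
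combination $\sum_vw_vg_v$ of bounded probability densities, where each $g_v$ is
$\lambda$-regular in some box $B_v$, and
\[
\sum_vw_vJ_\lambda(g_v,B_v)\le\int g\log g+\log H+3\eta .
\]
\end{lemma}

\begin{proof}
Put $u_0=g$. Given $u_v$, let $m_v=\int u_v$, and let $S_v$ be the supremum of
$|T|^{-\lambda}\int_Tu_v$ over all boxes $T$. Then $m_v/H\le S_v\le\|g\|_\infty$.
Choose a box $B_v$ with $\int_{B_v}u_v\ge e^{-\eta}S_v|B_v|^\lambda$, and define
\[
u_{v+1}=(1-\eta1_{B_v})u_v,\qquad w_v=m_v-m_{v+1},\qquad g_v=(u_v-u_{v+1})/w_v.
\]
By the choice of $B_v$, the density $g_v$ is $\lambda$-regular in $B_v$. Moreover
$\|g\|_\infty|B_v|^\tau\ge e^{-\eta}m_v/H$. So $w_v$ is bounded below by a positive
increasing function of $m_v$. Hence $m_v\to0$, and $g=\sum_vw_vg_v$.

Since $g_v|B_v|^\lambda\le e^\eta Hu_v/m_v$, we have
\[
w_vJ_\lambda(g_v,B_v)\le w_v(\eta+\log H)+w_v\log(1/m_v)+\int(u_v-u_{v+1})\log u_v.
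\]
Now $\sum_vw_v\log(1/m_v)\le\int_0^1\log(1/t)\,dt=1$. Also $u_v\le u_{v+1}/(1-\eta)$,
so that almost everywhere
\[
\sum_v(u_v-u_{v+1})\log u_v\le\int_0^g\log\frac t{1-\eta}\,dt\le g\log g-g+2\eta g.
\]
After integration and summation the terms $1$ and $-1$ cancel, and the lemma follows.
\end{proof}

\begin{lemma}\label{functions}
Let $\mu$ be $\lambda$-regular in a box $W\subset\R^d$, where $d\le n$. Let $G$ belong
to a fixed definable family of functions, and suppose that $0\le G\le L$ on
$[0,1]^d$, where $L\ge2$. Then
\[
\int G^\lambda\,d\mu\le e^{C\zeta}\Big(\frac L{|W|}\Big)^{2\eps\tau}
\Big(\frac1{|W|}\int_{W\cap[0,1]^d}G+2\eta\Big)^\lambda .
\]
\end{lemma}

\begin{proof}
Put $s_i=\eta(1+\eta)^i$, and let $i_0\le C\eta^{-1}\log(L/\eta)$ be the first index
with $s_{i_0}\ge L$. For $1\le i\le i_0$, cover the subset of $W\cap[0,1]^d$ on which
$s_{i-1}<G\le s_i$ by Lemma~\ref{cover}, with $\rho=\eta|W|/(2Li_0)$. Give these boxes
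the weight $s_i$. Add the box $W$, with weight $\eta$. Summing over all these boxes
$T$, with their weights $s_T$, we have $G^\lambda\le\sum s_T^\lambda1_T$ on
$W\cap[0,1]^d$, and
\[
\sum s_T|T|\le(1+\eta)^2\int_{W\cap[0,1]^d}G+2\eta|W|.
\]
Their number $M$ satisfies $\log M\le2\eps\log(L/|W|)+C\log(1/\eta)$.
Now apply \eqref{holder}.
\end{proof}

\subsection*{The construction}
Let $E\subset K$ be compact, with $|E|>0$. Put $\Delta=\log(1/|E|)$, and let $X$ be
uniformly distributed in $E$. For $k\ge0$ put $\tau_k=(1-\theta)^k$, and define
$\lambda_k,\eta_k,\zeta_k$ accordingly. Then $\sum_k\zeta_k<\infty$ and
$\lambda_k-\lambda_{k-1}=\theta\tau_{k-1}$.

We choose random boxes $B_{k,j}$ in rounds $k=1,2,\dots$, each consisting of steps
$j=1,\dots,m$. Almost surely $\Pi_j(X)\in B_{k,j}$. Start with $B_{0,m}=[0,1]^n$.

At step $(k,j)$, let $g$ be the density of $\Pi_j(X)$ conditional on all previous
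choices, and let $B'$ be the box chosen last. Apply Lemma~\ref{smoothcover} with
$\rho=\eta_k|B'|$. It shows that $g$ is carried by at most
$C\eta_k^{-C}|B'|^{-\eps}$ boxes, of total measure at most $(1+2\eta_k)|B'|$.
By H\"older's inequality, Lemma~\ref{decomp} therefore applies with $\lambda=\lambda_k$ and
\begin{equation}\label{H}
\log H\le\lambda_k\log|B'|+\eps\tau_k\log(1/|B'|)+C\zeta_k .
\end{equation}
Choose the index $v$ with probability $(w_vg_v/g)(\Pi_j(X))$, and put $B_{k,j}=B_v$.
Conditional on all choices up to and including this one, $\Pi_j(X)$ has density
$g_v$. This density is $\lambda_k$-regular in $B_{k,j}$.

Let $W_{k,j}$ be the projection of $B_{k,j}$ to the first $n_j$ coordinates.
It is a box, it contains $\pi_j(X)$, and $|B_{k,j}|\le|W_{k,j}|\le1$. Write
\[
\ell_k=\log(1/|B_{k,m}|),\qquad a_k=\E\,\ell_k,\qquad b_{k,j}=\log(1/|W_{k,j}|).
\]

\subsection*{Step 1: use of the hypothesis}
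Let $T=K\cap\bigcap_j\Pi_j^{-1}(B_{k,j})$, where $k\ge1$. At the end of round $k$, the
conditional law of $\Pi_m(X)$ is carried by $\Pi_m(T)$. That set can be covered by
$C|T|^{-\eps}$ boxes of total measure at most $2|T|$. So \eqref{holder} gives
$1\le C|T|^{-\eps}(|T|/|B_{k,m}|)^{\lambda_k}$. Since $\eps\le\theta\lambda_k$,
\[
(1-\theta)\log(1/|T|)\le\ell_k+C.
\]
In particular,
\begin{equation}\label{compare}
b_{k,j}\le\log(1/|B_{k,j}|)\le2\ell_k+C .
\end{equation}
By Lemma~\ref{smoothcover}, $T$ contains a box $B$ with $|B|\ge C^{-1}|T|^{1+\eps}$.
Since $\pi_j(B)\subset W_{k,j}$, hypothesis (b) yields
\begin{equation}\label{test}
\sum_jc_jb_{k,j}\le(1+O(\theta))\ell_k+C .
\end{equation}

\subsection*{Step 2: the measure of $E$}
Let $J_k$ be the expectation of $J_{\lambda_k}(g,B_{k,m})$, where $g$ is the conditional
density at the end of round $k$. Thus $J_0=\Delta$ and $a_0=0$. The changes of
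coordinates preserve $\int g\log g$. By Lemma~\ref{decomp} and \eqref{H}, each step
of round $k$ increases the expectation of $J_{\lambda_k}$ by at most
$\eps\tau_k\E\log(1/|B'|)+C\zeta_k$. With \eqref{J}, this shows inductively that all
these expectations are finite. Raising $\lambda_{k-1}$ to $\lambda_k$ lowers the
expectation by $\theta\tau_{k-1}a_{k-1}$. Using \eqref{compare}, we obtain
\[
J_k\le J_{k-1}-\theta\tau_{k-1}a_{k-1}+\eps\tau_k(a_{k-1}+2ma_k)+C\zeta_k.
\]
Sum over $k$, and recall that $J_k\ge\tau_ka_k$ and $\eps=\theta^2$. The result is
\begin{equation}\label{upper}
\theta\sum_{k\ge1}\tau_ka_k\le(1+O(\theta))\Delta+C .
\end{equation}

\subsection*{Step 3: the measure of $\pi_j(E)$}
Fix $j$, and write $d=n_j$ and $W_k=W_{k,j}$. Let $\mathcal F_k$ record all choices up
to and including step $(k,j)$. Let $\mu_k$ be the law of $\pi_j(X)$ given $\mathcal F_k$.

The measure $\mu_k$ is $\lambda_k$-regular in $W_k$. Indeed, given a box $T\subset\R^d$,
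form the box $T^*\subset\R^n$ defined by the $d$ conditions for $T$ and the last $n-d$
conditions for $B_{k,j}$. Then $\mu_k(T)$ is the conditional probability that
$\Pi_j(X)\in T^*$, and $|T^*|/|B_{k,j}|=|T|/|W_k|$.

Let $0<\delta\le\frac12$. Put $Z=\pi_j(X)+\delta U$, where $U$ is uniformly distributed
in $[0,1]^d$ and independent of everything else. Let $P_k$ be the density of $Z$ given
$\mathcal F_k$. For $z\in[0,2]^d$ define
\[
Q_k(z)=\eta_k+\frac{|W_k\cap[0,1]^d\cap(z-\delta[0,1]^d)|}{\delta^d|W_k|}.
\]
Then $P_k\le\delta^{-d}$, $\ \eta_k\le Q_k\le2/|W_k|$, and $\int Q_k\le1+2^d\eta_k$.
In particular the quantities
\[
h_k=\E\log P_k(Z),\qquad\beta_k=\E\log Q_k(Z)
\]
are finite, and $\beta_k\le\E\,b_{k,j}+\log2$. By \cite{CLR}, all the functions $Q_k$,
for all values of $\delta$, belong to one definable family.

Put $\psi=Q_{k+1}/Q_k$. For each $u\in[0,1]^d$, apply Lemma~\ref{functions} to $\mu_k$
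and $G(y)=\psi(y+\delta u)$, with $L=2/(\eta_k|W_{k+1}|)$. The average over $u$ of
$|W_k|^{-1}\int_{W_k\cap[0,1]^d}G$ equals
\[
\int\psi\,(Q_k-\eta_k)\le\int Q_{k+1}\le1+2^d\eta_k.
\]
By the concavity of $t^{\lambda_k}$, therefore,
\[
\log\int\psi^{\lambda_k}P_k\le2\eps\tau_k(b_{k,j}+b_{k+1,j})+C\zeta_k .
\]
Given $\mathcal F_{k+1}$, the functions $\psi$ and $P_k$ are determined and $Z$ has
density $P_{k+1}$. So by Jensen's inequality the left side is at least the conditional
expectation of $\log(\psi^{\lambda_k}P_k/P_{k+1})(Z)$. With \eqref{compare}, this gives
\begin{equation}\label{step}
h_k\le h_{k+1}-\lambda_k(\beta_{k+1}-\beta_k)+4\eps\tau_k(a_k+a_{k+1})+C\zeta_k .
\end{equation}

Next apply Lemma~\ref{functions} to $G=\delta^{-d}1_{z-\delta[0,1]^d}$, with
$L=\delta^{-d}$. Its left side is then $\delta^{d\tau_k}P_k(z)$, and its last factor
is at most $(2Q_k(z))^{\lambda_k}$. Hence
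\begin{equation}\label{last}
h_k\le\lambda_k\beta_k+2d\tau_k\log(1/\delta)+2\tau_ka_k+C .
\end{equation}
Sum \eqref{step} over $1\le k<k_1$, use \eqref{last} for $k=k_1$, and let
$k_1\to\infty$. The two middle terms of \eqref{last} tend to zero, the second by
\eqref{upper}. Summation by parts, with $\lambda_0=0$, yields
\[
h_1\le\sum_{k\ge1}(\lambda_k-\lambda_{k-1})\,\E\,b_{k,j}+O(\eps)\sum_{k\ge1}\tau_ka_k+C .
\]
On the other hand, $Z$ lies in $\pi_j(E)+\delta[0,1]^d$, so
$h_1\ge-\log|\pi_j(E)+\delta[0,1]^d|$. The constant $C$ does not depend on $\delta$,
and $\pi_j(E)$ is compact. Letting $\delta\to0$ gives
\[
\log\frac1{|\pi_j(E)|}\le\frac\theta{1-\theta}\sum_{k\ge1}\tau_k\,\E\,b_{k,j}
+O(\theta^2)\sum_{k\ge1}\tau_ka_k+C .
\]
Multiply by $c_j$, sum over $j$, and apply \eqref{test} and then \eqref{upper}:
\[
\sum_jc_j\log\frac1{|\pi_j(E)|}\le(1+O(\theta))\,\theta\sum_{k\ge1}\tau_ka_k+C
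\le(1+O(\theta))\Delta+C.
\]
This is \eqref{sets}. \qed

\section{Proof of Theorem~\ref{thm:analytic}}

Write $c_j=1/p_j$, and $\nu=\nu(\Phi)$, $\nu_j=\nu(\pi_j\circ\Phi)$. We use the
following fact twice. In a definable family of $C^1$ maps between sets of the same
dimension, with nonvanishing Jacobians, the fibers are discrete and hence of bounded
cardinality. So the measure of the image is at least a constant times the integral of
the absolute Jacobian.

\begin{proof}[Proof of necessity]
Let $\Phi$ be a degeneration. Choose a small closed cube $U$ near the origin on which
$|\det\partial_u\Phi|\ge ct^\nu$ for small $t>0$. Then $E_t=\Phi(t,U)$ satisfies
$|E_t|\ge ct^\nu$.

By definable choice, there is a definable family of sets $\Sigma_t\subset U$ that
$\pi_j\circ\Phi(t,\cdot)$ maps bijectively onto $\pi_j(E_t)$. These sets have dimension
at most $n_j$. By Crofton's formula and uniform finiteness, their $n_j$-dimensional
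Hausdorff measures are bounded (see \cite{YC}). The area formula gives
$|\pi_j(E_t)|\le Ct^{\nu_j}$. Applying (a) to $f_j=1_{\pi_j(E_t)}$ and letting $t\to0$,
we find that $s\nu\ge\sum_jc_j\nu_j$ for every $s>1$.
\end{proof}

\begin{proof}[Proof of sufficiency]
By Theorem~\ref{thm:smooth}, it is enough to contradict \eqref{orders} when (b) fails
for some $r\ge1$, $\eps$, and $K$. We may take $K$ to be a finite union of cubes.
Let $\mathcal P$ be the compact semialgebraic set of polynomial maps
$\Psi:[0,1]^n\to K$ that have degree at most $r^n$ and constant Jacobian $J(\Psi)\ge0$.
Inverting the normalized coordinates of a box $B\subset K$ of degree $r$ gives
$\Psi\in\mathcal P$ with image $B$ and $J(\Psi)=|B|$.

Let $N_j(\Psi)$ be the maximum on $[0,1]^n$ of the absolute values of the
$n_j\times n_j$ minors of $\partial(\pi_j\circ\Psi)$. This is a subanalytic function on
$\mathcal P$. Since $\pi_j$ is a submersion, $N_j\ge cJ$. We claim that
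\begin{equation}\label{image}
|\pi_j(\Psi([0,1]^n))|\ge cN_j(\Psi)^{1+\eps/2}.
\end{equation}
Let $h$ be a minor with $\|h\|_\infty=N_j$. Its derivatives of each order are bounded
uniformly on $\mathcal P$. The Landau-Kolmogorov interpolation inequality therefore gives
$\|\nabla h\|_\infty\le CN_j^{1-\eps/(2n)}$. So $|h|\ge N_j/2$ on a cube of side
$cN_j^{\eps/(2n)}$. Restricting $\pi_j\circ\Psi$ to an $n_j$-dimensional slice of this
cube, in the variables of $h$, proves \eqref{image}.

Since (b) fails, \eqref{image} provides a sequence in $\mathcal P$ along which $J>0$ and
$J^{1+\eps}\prod_jN_j^{-(1+\eps/2)c_j}\to\infty$. Because $N_j\ge cJ$, it follows that
$J\to0$. For the same reason there are rational numbers $\sigma>1$ and
$c_j'\in[0,c_j]$ such that, eventually,
\begin{equation}\label{bad}
J>0\quad\text{and}\quad J^\sigma\ge\prod_jN_j^{c_j'}.
\end{equation}
These conditions define a subanalytic subset of $\mathcal P$, whose closure meets
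$\{J=0\}$. The curve selection lemma \cite{BM} gives an arc $\Psi_t$, analytic at
$t=0$, which satisfies \eqref{bad} for small $t>0$ and has $J(\Psi_0)=0$.
Then $\Phi(t,u)=\Psi_t(u)$ is a degeneration with $\nu\ge1$. We have
$J(\Psi_t)\le Ct^\nu$ and $N_j(\Psi_t)\ge ct^{\nu_j}$. Thus
$\nu<\sigma\nu\le\sum_jc_j'\nu_j\le\sum_jc_j\nu_j$, contrary to \eqref{orders}.
\end{proof}

\section{Proof of Theorem~\ref{thm:discrete}}

This proof is independent of the preceding ones, and uses the polynomial method.
The offsets $h_y$ below are the handicaps of Tidor, Yu, and Zhao \cite{TYZ}.
The numbers $T_i(y)$, and the differentiation argument used to estimate them, are
modeled on the successive minima of Ambro and Ito \cite{AI}.

\begin{lemma}\label{cut}
Let $\mu$ be a probability measure with finite support $Y\subset\K^e$, and let $M\ge1$.
For $y\in Y$ there are integers $0\le T_1(y)\le\dots\le T_e(y)\le M$ such that
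\[
\prod_{i=1}^e(T_i(y)+1)\ge\mu(y)\binom{M+e}e,
\]
and such that the following holds. For each irreducible variety $W\subset\K^e$ of
dimension $i\ge1$, there is a polynomial of degree at most $M$ that does not vanish
identically on $W$, but vanishes to order at least $T_i(y)$ at every $y\in Y\cap W$.
\end{lemma}

\begin{proof}
Put $A=\binom{M+e}e$. For $h\in\mathbb Z^Y$ and $s\in\mathbb Z$, let $F_s(h)$ be the space of
polynomials of degree at most $M$ that vanish to order at least $s+h_y$ at each
$y\in Y$. Define
\[
\Theta(h)=\sum_{s\in\mathbb Z}\big(\dim F_s(h)-A1_{s\le0}\big)+A\sum_y\mu(y)h_y .
\]
The first sum has finitely many nonzero terms, and is at most $A(M-\max h)$.
Adding a constant to $h$ leaves $\Theta$ unchanged. Hence $\Theta$ attains its maximum
at some $h$, which we fix. Write $F_s=F_s(h)$.

Let $G_s(y)$ be the space of homogeneous parts of degree $s+h_y$, at $y$, of the
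elements of $F_s$. Increasing $h_y$ by one lowers $\dim F_s$ by $\dim G_s(y)$.
By maximality,
\begin{equation}\label{handicap}
\sum_s\dim G_s(y)\ge A\mu(y).
\end{equation}
Let $s(W)$ be the largest $s$ such that some element of $F_s$ does not vanish
identically on $W$. Define $T_i(y)$ to be the minimum of $s(W)+h_y$ over irreducible
$W\ni y$ of dimension $i$. These numbers are nondecreasing in $i$ and at most $M$.
An element of $F_{s(W)}$ supplies the required polynomial.

It remains to bound their product. Fix $y$, and let $W_i$ attain the minimum defining
$T_i(y)$. Choose generic affine coordinates $z$ centered at $y$. Then for each $i$, the
tangent cone of $W_i$ at $y$ projects onto the space of the first $i$ coordinates.
Let $P\in F_s$ have nonzero homogeneous part $P_0\in G_s(y)$. Let $z^\alpha$ be the
leading monomial of $P_0$, in the lexicographic order with $z_e>\dots>z_1$.
Put $\beta=(0,\dots,0,\alpha_{i+1},\dots,\alpha_e)$.

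The Hasse derivative $\partial^\beta P$ belongs to $F_{s-|\beta|}$. Its lowest
homogeneous part $\partial^\beta P_0$ is a nonzero polynomial in $z_1,\dots,z_i$ alone,
so it does not vanish on the tangent cone of $W_i$. Hence $\partial^\beta P$ does not
vanish on $W_i$, and $s-|\beta|\le s(W_i)$. That is,
\[
\alpha_1+\dots+\alpha_i\le T_i(y)\quad\text{for every }i.
\]
The left side of \eqref{handicap} is the number of leading monomials that occur.
It follows that every $T_i(y)$ is nonnegative, and that this number is at most
$\prod_i(T_i(y)+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Discard the indices with $p_j=\infty$, and put $c_j=1/p_j$. It suffices to sum over a
finite set $E$, and to assume that $\mu_j=f_j^{p_j}$ is a probability measure with
support $\pi_j(E)$. For large $M$, let $T_{j,l}$ be the numbers that Lemma~\ref{cut}
associates to $\mu_j$, and put $T_{j,0}=0$. Let $\omega_0=0$ when proving \eqref{disc},
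and $\omega_0=\lfloor M/q\rfloor$ when proving \eqref{finite}. For $x\in E$ and
$1\le i\le n$, define
\[
\omega_i(x)=\min_V\ \max\Big(\omega_0,\ \max_jT_{j,\dim\pi_j(V)}(\pi_j(x))\Big),
\]
where $V\subset X$ ranges over the irreducible varieties of dimension $i$ through $x$.

Let $V\subset X$ be irreducible, of dimension $i\ge1$. For each $j$ with
$\dim\pi_j(V)\ge1$, take the polynomial that Lemma~\ref{cut} provides for the closure of
$\pi_j(V)$, and compose it with $\pi_j$. Multiply these polynomials together.
When proving \eqref{finite}, multiply also by $(x_l^q-x_l)^{\omega_0}$, where the
coordinate $x_l$ is nonconstant on $V$. The product has degree at most $R=(m+1)dM$.
It does not vanish identically on $V$, and it vanishes to order at least $\omega_i(x)$
at each $x\in E\cap V$.

Let $\sum e_{V'}V'$ be the cycle that it cuts out on $V$. By B\'ezout's theorem and the
inequality for multiplicities of a proper intersection \cite[\S12.4]{Fulton},
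\[
\sum e_{V'}\deg V'\le R\deg V,\qquad
\sum e_{V'}\mult_xV'\ge\omega_i(x)\mult_xV .
\]
Induction on the dimension now gives
\[
\sum_{x\in E\cap V}\mult_x(V)\prod_{i=1}^{\dim V}\omega_i(x)\le R^{\dim V}\deg V.
\]
In particular,
\begin{equation}\label{bezout}
\sum_{x\in E}\prod_{i=1}^n\omega_i(x)\le R^n\deg X .
\end{equation}

Fix $x\in E$, and write $\hat a=(a+1)/(M+1)$. Let $\hat\omega_0\le\sigma<1$. Consider the
largest $i\ge1$ with $\hat\omega_i(x)\le\sigma$, if there is one, and a variety $V$
attaining the corresponding minimum. The definition of $\kappa$, applied to $V$, shows that
\[
\#\{i\ge1:\hat\omega_i(x)\le\sigma\}\le\kappa+\sum_jc_j\,\#\{l\ge1:\hat T_{j,l}(\pi_j(x))\le\sigma\}.
\]
Integrate against $d\sigma/\sigma$ over $[\hat\omega_0,1)$, and use Lemma~\ref{cut}:
\[
\prod_{i=1}^n\hat\omega_i(x)\ge\hat\omega_0^{\,\kappa}\prod_j\prod_{l=1}^{n_j}\hat T_{j,l}(\pi_j(x))^{c_j}
\ge\hat\omega_0^{\,\kappa}\prod_j\Big(\frac{\mu_j(\pi_j(x))}{n_j!}\Big)^{c_j}.
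\]
The factor $\hat\omega_0^{\,\kappa}$ equals $1$ in the case of \eqref{disc}, and is at
least $q^{-\kappa}$ in the case of \eqref{finite}. The left side is at most
$M^{-n}\prod_i\omega_i(x)+O(1/M)$. Sum over $E$, use \eqref{bezout}, and let
$M\to\infty$. This proves both inequalities.

Finally let $\K=\overline\F_p$, and let $V$ attain the maximum defining $\kappa$.
Let $\F_q$ be a large field over which $V$ and the $\pi_j$ are defined. Take $f_j$ to be
the indicator function of the $\F_q$-points of the closure of $\pi_j(V)$. By the
Lang-Weil estimate \cite{LW}, the left side of \eqref{finite} is at least $cq^{\dim V}$,
while $\|f_j\|_{\ell^{p_j}}\le Cq^{c_j\dim\pi_j(V)}$. This proves the last assertion.
\end{proof}

\end{document}
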